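\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newcommand{\p}{\mathbf P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Ol}{\mathcal O}
\newcommand{\Li}{\mathcal L}
\newcommand{\A}{\mathcal A}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eop}{\hfill$\square$\medskip}
\newcommand{\step}[1]{\bigskip\noindent{\bf #1}\ }

\begin{document}

\title{A characterization theorem for weighted complete intersections
in arbitrary characteristic.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Fano manifolds whose tangent bundle fails to be ample on rational
curves of low degree by a bounded amount. We prove that, in large dimension
and in any characteristic, such a manifold is a purely inseparable image of a
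weighted complete intersection. If it is separably rationally connected, it is
itself a weighted complete intersection. This applies to the manifolds on which
a fixed exterior power of the tangent bundle is ample.
\end{abstract}

\section{Introduction}

Throughout, $X$ is a smooth projective variety of dimension $n$ over an
algebraically closed field $k$ of characteristic $p\geq0$, with tangent bundle
$TX$ and canonical class $K_X$.

One would like to recognize $X$ from the positivity of $TX$. The model for such
results is Mori's theorem, whose proof uses the ampleness of $TX$ only on
rational curves, once $X$ is known to be Fano.

\medskip\noindent
{\bf Theorem} (see \cite{Mo}). {\it If $TX$ is ample, then $X=\p^n$.}

\medskip
The first step beyond it is also known in every characteristic, in two forms.

\medskip\noindent
{\bf Theorem} (see \cite{CS}). {\it If $n\geq5$ and $\wedge^2TX$ is ample, then
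$X$ is $\p^n$ or a quadric.}

\medskip\noindent
{\bf Theorem} (see \cite{KK} and \cite{An}). {\it If $K_X+\det E$ is not nef for
an ample vector bundle $E$ of rank at least $n-1$, then $X$ is $\p^n$, a quadric
or a scroll over a curve.}

\medskip
Over the complex numbers, the higher exterior powers of $TX$ are studied in
\cite{LOY}, \cite{Wa} and \cite{Ga}; these papers leave open the structure of
the Fano manifolds of Picard number one which occur. In positive characteristic
there are further difficulties: Kodaira vanishing is not available, and a
covering family of rational curves may have no free member.

We treat all the subsequent steps at once, when the dimension is large. Fix an
integer $\delta\geq0$ and consider the following condition.
\begin{itemize}
\item[$(*_\delta)$] If $f:\p^1\to X$ is the normalization of a rational curve of
anticanonical degree at most $n+1$, then $h^0(\p^1,f^*\Omega_X)\leq\delta$.
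\end{itemize}
For $\delta=0$ this says that $f^*TX$ is ample.

\begin{theorem}\label{A}
For every $\delta$ there is a number $n_0=n_0(\delta)$, independent of $k$, with
the following property. Let $X$ be a Fano manifold of dimension $n\geq n_0$
which satisfies $(*_\delta)$.
\begin{itemize}
\item[i)] There is a finite, flat, purely inseparable morphism $\pi:Y\to X$ from
a normal weighted complete intersection
$$Y=Y_{d_1,\dots,d_e}\subset\p(w_0,\dots,w_{n+e}),$$
with $\Ol_Y(1)$ invertible, $\sum d_j\leq n_0$ and $\sum(w_i-1)\leq n_0$.
\item[ii)] The morphism $\pi$ is an isomorphism in each of the following cases:
\begin{itemize}
\item[a)] $p=0$, or $X$ is separably rationally connected;
\item[b)] $p>n_0$ and the index of $X$ is greater than $(n+1)/2$;
\item[c)] $p>n_0$ and $p$ divides none of $n+1-\delta,\dots,n+1$.
\end{itemize}
\end{itemize}
\end{theorem}

Part i) assumes nothing about the index, about sections of line bundles or about
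free curves. Conversely, a smooth weighted complete intersection of given
multidegree and large dimension satisfies $(*_\delta)$ with
$\delta=\sum(d_j-1)$ (see the last section).

As a consequence we obtain an analogue of the theorems of Mori and Cho--Sato for
every exterior power.

\begin{theorem}\label{B}
Assume that $\wedge^{\delta+1}TX$ is ample and $n\geq n_0(\delta)$. Then the
conclusions of Theorem \ref{A} hold. In particular $X$ is universally
homeomorphic to a weighted complete intersection, and it is one if $p=0$.
\end{theorem}

The proof first finds a plane in $X$. For this we bend and break inside the
space of minimal rational curves through a point; the necessary estimate comes
from a Chern class identity on the space of triangles. We then enlarge the plane
to a large linear space on which $TX$ is the cohomology of a monad. Here we use
the method of infinitesimal extension known from the Babylonian tower theorems
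(see \cite{BV}, \cite{Fl}, \cite{CT}, \cite{Co}). The monad supplies the
variables and the equations of $Y$.

In the last section we adapt a construction of Waldron and Witaszek \cite{WW} to
show that $\pi$ cannot be dispensed with, for any $p>0$. The same examples
disprove the conjecture on uniform bundles stated in \cite{An}.

\section{Proofs}

We refer to \cite{Ko} for rational curves. A quantity is {\it bounded} if it is
bounded in terms of $\delta$ alone, and the same holds for the constants in
$O(\cdot)$. From Step 3 on there is an auxiliary integer $m$, large in terms of
$\delta$; bounds never depend on $m$. We take $n$ large in terms of $\delta$ and
$m$. A vector bundle is {\it split} if it is a sum of line bundles $\Ol(t)$, and
$H^i_*(E)=\bigoplus_tH^i(E(t))$.

\medskip\noindent
{\bf Proof} (of Theorem \ref{A}, part i). We divide it into six steps.

\step{Step 1. Lines.}
For $f$ as in $(*_\delta)$ write $f^*TX=\bigoplus\Ol(a_i)$. Then
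\begin{equation}\label{split}
\sum\max(0,1-a_i)\leq\delta,\qquad\sum\max(0,a_i-1)\leq\delta+1 .
\end{equation}
Some $a_i$ is at least $2$. Hence
\begin{equation}\label{low}
-K_X\cdot\Gamma\geq n+1-\delta>(n+1)/2\quad\hbox{for every rational curve }\Gamma\subset X,
\end{equation}
and all families of rational curves of degree at most $n+1$ are unsplit. By
Mori's theorem (\cite{Ko}, II.5.14) one such irreducible family $\mathcal V$
covers $X$; let $r$ be its anticanonical degree.

The members of any of these families through a point of its locus sweep out a
set of dimension at least $n-\delta$, on which all curves are numerically
proportional to the family (\cite{Ko}, IV.2.6, IV.3.13.3). Two such sets through
the same point share a curve. So $\rho(X)=1$ by the cone theorem. By \cite{Ko},
IV.4.16, $X$ is then chain connected with respect to $\mathcal V$.

Put $h=-K_X/r$. A {\it line} is a morphism $\p^1\to X$ of $h$-degree $1$. By
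(\ref{low}) it is birational onto its image, and by bend and break only finitely
many lines, up to parametrization, join two distinct points. A morphism
$\p^j\to X$ is {\it linear} if it takes straight lines to lines. We fix a very
ample line bundle $H$, and call $\nu$ its degree on lines.

Let $M_x$ be the space of one-pointed genus zero stable maps of $h$-degree $1$
whose marked point goes to $x$. It is a projective scheme \cite{AO}. By
(\ref{low}) these maps are lines and have no automorphisms. So there is a
universal $\p^1$-bundle over $M_x$, with a section $\sigma_0$ contracted to $x$.
The components of $M_x$ have dimension at least $r-2$. Let $\Li$ be the conormal
bundle of $\sigma_0$, and put $\Ol(1)=\Ol(\sigma_0)\otimes\Li$. Then $H$ pulls
back to $\Ol(\nu)$.

Over any subvariety of $M_x$, a member of $|H|$ missing $x$ cuts out a
multisection. Let $V$ be the normalization of one of its components. Over $V$
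the family is $\p(\Ol\oplus\Li)$, with a section $\sigma_\infty$ disjoint from
$\sigma_0$ and $\Ol(1)=\Ol(\sigma_\infty)$. We call it a {\it cone} with base
$V$. The map $V=\sigma_\infty\to X$ is finite and pulls $H$ back to $\Li^\nu$.
In particular $\Li$ is ample on $M_x$.

We will use two elementary lemmas several times.

\begin{lemma}\label{tsen}
Given $b$ and $j$, let $W$ be a vector space of sufficiently large dimension.
Any $b$ polynomials on $W$ (or on $W\times W$), of degree at most $b$ and without
constant term, vanish on $W'$ (or on $W'\times W'$) for some subspace $W'$ of
dimension $j$.
\end{lemma}

\pf Suppose that a subspace $W'$ of dimension less than $j$ works. The condition
that $W'+kv$ works is a system of homogeneous equations of positive degree in
$v$, whose number depends only on $b$ and $j$. It has a nonzero solution in a
complement of $W'$. \eop

\begin{lemma}\label{base}
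Let $\varphi:\p^3\dashrightarrow X\subset\p(H^0(H)^*)$ be given by forms of
degree $\nu$ with no common zero on a plane $\Pi$. If the forms vanish at a point
$v$, then $\varphi$ is the projection from $v$ to $\Pi$ followed by
$\varphi|_\Pi$.
\end{lemma}

\pf The base locus is finite. A general straight line $\ell$ through $v$ is a
limit of straight lines missing the base locus. The limit of their images is a
cycle of rational curves of $h$-degree $1$, so it is integral by (\ref{low}). It
contains $\varphi(\ell)$, which has smaller degree. So $\varphi(\ell)$ is a
point. \eop

\step{Step 2. A plane.}
Let $\tau:T\to Z$ be a $\p^1$-bundle with a section, over a projective base, and
let $\psi:T\to X$ take the fibers to lines. Write $\psi^*h=\xi+\tau^*\lambda$,
where $\xi$ is the class of a section and $\lambda\in{\rm Pic}(Z)_\Q$. Put
$$Q=R\tau_*\big(\psi^*TX(-2h)\big).$$
By this we mean the perfect complex $R\tau_*(\psi^*TX(-2\xi))$, formally twisted
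by $-2\lambda$. It has rank $r-n$, and its Chern classes, with rational
coefficients, commute with base change.

If $s_1,s_2$ are sections and $u_i=s_i^*\psi^*h$, then
\begin{equation}\label{diff}
{\rm ch}(s_1^*\psi^*TX)e^{-u_1}-{\rm ch}(s_2^*\psi^*TX)e^{-u_2}
=(e^{u_1}-e^{u_2})\,{\rm ch}\,Q .
\end{equation}
Indeed this is clear with $\Ol(\xi)$ or $\Ol(2\xi)$ in place of $\psi^*TX$, and
these generate $K^0(T)$ over $K^0(Z)$.

By (\ref{split}), the untwisted complex is represented by a map of bundles whose
kernel and cokernel have dimension at most $\delta+1$ at every point. A Schur
class of the difference of two bundles is supported on the locus where the kernel
and cokernel have dimensions at least $a$ and $b$, as soon as its partition
contains the corresponding $a\times b$ rectangle (\cite{Pr}, Theorem 3.4). Thus
\begin{equation}\label{schur}
\det\big(c_{\mu_i-i+j}(Q)\big)_{1\leq i,j\leq\delta+2}=0
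\quad\hbox{if }\mu_1\geq\dots\geq\mu_{\delta+2}\geq\delta+2 .
\end{equation}
The formal twist does no harm: the vanishing holds for all twists by line
bundles, and it is polynomial in the twist.

We now fix $x\in X$ and consider $Q$ on $M_x$.

\begin{lemma}\label{est}
Let $\gamma:\Gamma\to M_x$ be a nonconstant map from a smooth projective curve of
genus $g$. Let $a=\deg\gamma^*\Li$, and let $D\subset\Gamma$ consist of $b$
points. Then $\deg\gamma^*Q\leq O(a)$, and
$$\dim_{[\gamma]}{\rm Hom}(\Gamma,M_x;\gamma|_D)\geq
n(a-b+1-g)+\deg\gamma^*Q-O(a+b+g).$$
\end{lemma}

\pf Let $\tau:T\to\Gamma$ be the family; we omit $\gamma^*$. The bundle
$E=\psi^*TX(-1)$ is trivial on $\sigma_0$. For $E'=E$ or $E^*$, filter
$\tau_*E'(-\sigma_0)$ by the subsheaves $\tau_*E'(-j\sigma_0)$, $j\geq1$. The
$j$-th quotient embeds in $(\Li^j)^{\oplus n}$. By (\ref{split}) it vanishes for
$j>\delta+1$, and the total rank is at most $\delta+1$. Hence, for every line
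bundle $M$ on $\Gamma$,
$$\deg\tau_*E'(-\sigma_0)\leq O(a),\qquad
h^0(\tau_*E'(-\sigma_0)\otimes M)\leq O(a+|\deg M|).$$
We have $Q\otimes\Li=R\tau_*E(-\sigma_0)$. Since
$\omega_{T/\Gamma}=\Ol(-2\sigma_0)\otimes\Li^{-1}$, the dual of
$R^1\tau_*E(-\sigma_0)$ is $\tau_*E^*(-\sigma_0)\otimes\Li^{-1}$. The first
assertion follows.

Let $F=\psi^*TX(-\sigma_0-\tau^*D)=E\otimes\Li(-D)$. Restricting to $\sigma_0$
gives
$$\chi(F)=n\chi(\Li(-D))+\chi(Q\otimes\Li^2(-D))
=n(a-b+1-g)+\deg Q+O(a+b+g).$$
Serre duality and the estimate above give $h^2(F)=O(a+b+g)$. The deformations of
$\psi$ which are fixed on $\sigma_0+\tau^*D$ have dimension at least
$h^0(F)-h^1(F)=\chi(F)-h^2(F)$ (\cite{Ko}, II.1.7). Two of them induce the same
map to $M_x$ only if they differ by an automorphism of $(T,\sigma_0)$ over
$\Gamma$. These form a group of dimension at most $h^0(\Li)+1\leq a+2$. \eop

By the first assertion there is a bounded integer $b_0$ such that, for
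$\Theta=b_0\Li-c_1(Q)$, the class $\Theta-\Li$ is nef. So $\Theta$ is ample. The
main point is a bound in the opposite direction.

\begin{proposition}\label{tri}
There is a curve $\Gamma\subset M_x$ with
$\Theta\cdot\Gamma\leq O(\Li\cdot\Gamma)$.
\end{proposition}

\pf Choose a line through $x$ and two more distinct points of $X$ on it. Over a
component of $M_x$ containing this line, of dimension $d\geq r-2$, take two cones
with bases $V_1,V_2$, whose sections at infinity pass through the two points. Let
$U$ be the projective variety of lines with two, possibly equal, marked points,
in a maximal irreducible family containing our line. It has dimension at least
$n+r-1$.

Let $Z$ be a component of $(V_1\times V_2)\times_{X\times X}U$ through the given
configuration. It parametrizes triangles with one vertex at $x$. Since $X$ is
smooth, $\dim Z\geq2d-\delta$. The two moving vertices are in general distinct,
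so $Z$ is generically finite over $V_1\times V_2$. Let $u,v$ be the pull-backs of
$\Li$ from $V_1,V_2$, and let $Q_1,Q_2,Q_3$ correspond to the three sides. By
(\ref{diff}),
\begin{equation}\label{coc}
(e^u-1)\,{\rm ch}\,Q_1-(e^v-1)\,{\rm ch}\,Q_2=(e^u-e^v)\,{\rm ch}\,Q_3 .
\end{equation}

Let $\mathcal R$ be the polynomial ring over $\Q$ in symbols $u,v,c_j(Q_i)$,
modulo (\ref{schur}) for each $Q_i$ and the homogeneous parts of (\ref{coc}). It
depends only on $\delta$ and on the bounded integer $r-n$. We claim that, for a
suitable bounded $b$, the element
$$\Phi=\prod_{(i,j)\neq(0,0)}(iu+jv)\cdot\prod_{i,j}
\big(c_1(Q_1)-c_1(Q_2)-iu-jv\big),\qquad|i|,|j|\leq b,$$
is nilpotent in $\mathcal R$.

It suffices to see that $\Phi$ vanishes under every homomorphism to an
algebraically closed field $K$. By (\ref{schur}), the vectors
$(c_{j+1},\dots,c_{j+\delta+2})(Q_i)$, $j\geq0$, lie in a hyperplane of
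$K^{\delta+2}$. So the Chern series of $Q_i$ is a quotient of two polynomials of
degree at most $\delta+1$. Consequently
$$\sum_j{\rm ch}_j(Q_i)t^j=\sum_{\alpha\in K}m_{i\alpha}e^{\alpha t},$$
with integers $m_{i\alpha}$ and $\sum|m_{i\alpha}|$ bounded.

Link two of the exponents which occur if they differ by $\pm u$, $\pm v$ or
$\pm(u-v)$. Exponentials are linearly independent, so (\ref{coc}) holds
separately for each connected cluster. The exponents of a cluster have the form
$\alpha_0+iu+jv$ with $i,j$ bounded. We may assume that the first product in
$\Phi$ is nonzero. Then the relation for the cluster is an identity of Laurent
polynomials of bounded size,
$$(z_1-1)q_1-(z_2-1)q_2=(z_1-z_2)q_3,\qquad z_1=e^{ut},\ z_2=e^{vt}.$$
Its linear part at $(1,1)$ gives $q_1(1,1)=q_3(1,1)=q_2(1,1)$. Therefore
$\alpha_0$ cancels from the contribution of the cluster to $c_1(Q_1)-c_1(Q_2)$.
So this difference is a bounded integral combination of $u$ and $v$, which proves
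the claim.

Thus a bounded power of $\Phi$ kills $[Z]$. Write this power as $v^s\Psi$ with
$v\nmid\Psi$. The image $Z_2$ of $Z$ in $V_2$, and the general fiber $F$ of
$Z\to Z_2$, have dimension at least $d-\delta$; moreover $F$ is generically finite
over $V_1$. Multiplying by $v^{\dim Z_2-s}$, we see that $\Psi\cdot[F]$ is
numerically trivial. On $F$ the classes $v$ and $c_1(Q_2)$ vanish. So, up to a
constant, $\Psi$ becomes a bounded power of $u$ times a form in $\Theta,u$ which
is monic in $\Theta$ and has bounded degree and coefficients.

The positive numbers $\mu_j=\Theta^ju^{\dim F-j}\cdot F$ therefore satisfy
$\mu_l\leq O(\max_{j<l}\mu_j)$ for some bounded $l$. Hence
$\mu_{j+1}\leq O(\mu_j)$ for some $j$. The class
$\Theta^ju^{\dim F-j-1}\cdot[F]$ pushes forward to a nonzero effective $1$-cycle
on $M_x$, and one of its components is the required curve. \eop

\begin{proposition}\label{plane}
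There is a linear map $f:\p^2\to X$ with $\chi(f^*TX(-2))$ bounded.
\end{proposition}

\pf Let first $p>0$. Compose the normalization of $\Gamma$ with a power of
Frobenius, so that $a\gg g$. We still have $\Theta\cdot\Gamma=O(a)$ and
$\deg Q\geq-O(a)$. For $b=\lfloor a/2\rfloor$ the dimension in Lemma \ref{est} is
positive. By the bend and break lemma of Miyaoka and Mori (\cite{De}, Proposition
3.5, which allows singular targets), $M_x$ contains a rational curve of
$\Theta$-degree at most $2\,\Theta\cdot\Gamma/b$, which is bounded. For $p=0$ the
same follows by the usual reduction modulo primes, as the proof of Lemma
\ref{est} uses (\ref{split}) only for the general fiber of $T$.

Take a rational curve in $M_x$ of least $\Theta$-degree. On it $a$ and $\deg Q$
are bounded. If $a\geq2$, Lemma \ref{est} with $b=2$ gives at least $n-O(1)\geq2$
parameters. The curve would then break (\cite{De}, Proposition 3.2), contrary to
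minimality. So $a=1$, the surface $T$ is the blow-up of $\p^2$ with exceptional
curve $\sigma_0$, and $\psi$ descends to a linear map $f$. Finally
$\chi(f^*TX(-2))=\chi(\p^1,Q)$ is bounded. \eop

\step{Step 3. A large linear space.}
The rank of $TX$ is not bounded, so we need the following version of a standard
estimate.

\begin{lemma}\label{coh}
Let $f:\p^j\to X$, $j=2$ or $3$, be linear and restrict on a plane $\Pi$ to the
map of Proposition \ref{plane}. For $0<i<j$, the module $H^i_*(f^*TX)$ has
bounded dimension and lies in a bounded range of degrees.
\end{lemma}

\pf Let $E=f^*TX(-1)$, and first let $j=2$. Fix a straight line $\ell$. By
(\ref{split}), $h^0(E(-1))\leq\sum_{t<0}h^0(E_\ell(t))$ is bounded, and so is
$h^2(E(-1))=h^0(E^*(-2))$. Hence $h^1(E(-1))$ is bounded. From
$h^1(E(t))\leq h^1(E(t-1))+h^1(E_\ell(t))$ we get a bound for all $t\geq-1$.

Beyond the regularity of $E_\ell$, which is bounded, $h^1(E(t))$ decreases
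strictly until it is zero. Indeed, if it does not drop at $t$, then
$H^0(E(t))\to H^0(E_\ell(t))$ is onto; it is then onto for all larger $t$, so
$h^1$ never drops again. The same argument applies to $E^*$, since
$\chi(E^*(-1))=\chi(E(-1))-\chi(E_\ell(-1))$. Serre duality covers $t\leq-2$.

For $j=3$ we have $h^1(E(t))\leq\sum_{t'\leq t}h^1(E_\Pi(t'))$. The bundle
$E_\Pi$ has bounded regularity, so the same strict decrease takes place. For $H^2$
use $E^*$. \eop

\begin{proposition}\label{monad}
There are a linear map $f:P=\p^m\to X$ and a monad of split bundles
$A\to B\to C$ with cohomology $f^*TX$, such that:
\begin{itemize}
\item[1)] $B=B_1\oplus B'$, where $B_1$ is the sum of all summands $\Ol(1)$, and
$A,B',C$ have bounded ranks and summands of bounded degrees;
\item[2)] the summands of $A$ have degree $\leq0$, and $B_1\to C$ is onto;
\item[3)] the map $\Ol(1)^{m+1}\to TP\to f^*TX$ lifts to $\ker(B\to C)$, and the
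lift makes $\Ol(1)^{m+1}$ a direct summand of $B$.
\end{itemize}
\end{proposition}

\pf Start with the plane $f:\Pi\to X$. Let $W\subset H^0(f^*TX(-1))$ be a
complement to the image of $H^0(T\Pi(-1))$. We have
$\chi(f^*TX(-1))=\chi(f^*TX(-2))+r$, and $h^2$ is bounded, so
$\dim W\geq n-O(1)$. Regard $\Pi$ as a subspace of the projective space of lines
of $k^3\oplus W$. The tautological map $W\otimes\Ol(1)\to f^*TX$ extends $f$ to
the first infinitesimal neighborhood of $\Pi$.

The obstruction to passing to the $i$-th neighborhood lies in
$H^1(f^*TX(-i))\otimes S^iW^*$. By Lemma \ref{coh} it is a bounded system of
forms on $W$, and it is zero once $i$ exceeds a bound. Applying Lemma \ref{tsen}
a bounded number of times, we shrink $W$ so that $f$ extends to the formal
completion. The dimension of $W$ remains as large as we wish.

Since $H^1_*(\Ol_\Pi)=0$, the pull-back of $H$ is $\Ol(\nu)$. Its formal sections
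are forms of degree $\nu$, so the extension is a rational map. Suppose that $v$
is a base point. By Lemma \ref{base}, on the span of $\Pi$ and $v$ the map
factors through a projection to $\Pi$. Then the $W$-component of $v$, which is
nonzero, lies in the image of $H^0(T\Pi(-1))$. This is impossible. So $f$ extends
to a linear map from a projective space $P$ of large dimension.

Put $E=f^*TX$ and fix $\Pi\subset\p^3\subset P$. Choose minimal generators of
$H^1_*(E|_{\p^3})$. The obstructions to lifting them to the infinitesimal
neighborhoods of $\p^3$ are forms with coefficients in $H^2_*(E|_{\p^3})$. As
before, we can shrink $P$ so that they all vanish. The classes then lift to the
subscheme defined by high powers of the linear equations of $\p^3$. By the Koszul
complex and Serre vanishing they lift from there to $P$. We get an extension
$0\to E\to E_1\to C\to0$ on $P$, with $C$ split and $H^1_*(E_1|_{\p^3})=0$.

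Now $H^2_*(E_1^*|_{\p^3})=0$, so generators of
$H^1_*(E_1^*|_{\p^3})=H^1_*(E^*|_{\p^3})$ also lift to $P$. They give
$0\to A\to B\to E_1\to0$, with $A$ split and with $B|_{\p^3}$ having no
intermediate cohomology. By Horrocks' criterion \cite{Ho}, $B$ is split on $\p^3$
and hence on $P$. The bounds on $A$ and $C$ come from Lemma \ref{coh}. The bound
on $B'$ follows by estimating $h^0(B(-2))+h^1(B(-2))$ on a straight line. This
gives 1). After cancelling summands, no entry of the two maps is a nonzero
constant.

A summand of $A$ of positive degree would map to $B'$ only, by boundedly many
forms of positive degree. These have a common zero, which is impossible. Next,
$B_1\to C$ is onto along the locus where the entries of $B'\to C$ vanish, and
this locus has bounded codimension. So $B_1\to C$ is onto outside a set of
bounded dimension, which we avoid by shrinking $P$. This gives 2).

Let $V$ be the vector space underlying $P$. The map $V\otimes\Ol(1)\to f^*TX$
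lifts uniquely to $\ker(B\to C)$, since $H^0(A(-1))=H^1(A(-1))=0$. Its component
in $B_1$ is a constant matrix; let $V_0\subset V$ be the kernel. Its component in
$B'$ is a bounded system of polynomials on $V\times V$. If $V_0$ were large, Lemma
\ref{tsen} would give a straight line on which $f$ has zero differential. This is
absurd, as lines are birational onto their images. So $V_0$ has bounded dimension.
We replace $V$ by an $(m+1)$-dimensional subspace meeting $V_0$ trivially, and
obtain 3). \eop

\step{Step 4. The complete intersection.}
Write $B=\Ol(1)^{m+1}\oplus B''$ according to 3), and put $N=\ker(B''\to C)$. The
Euler section $\Ol\to\Ol(1)^{m+1}$ lands in $A$, where it is a direct summand by
2). Let $A_0=A/\Ol$; it is split with degrees $\leq0$. We have an exact sequence
\begin{equation}\label{tang}
0\to A_0\to TP\oplus N\to f^*TX\to0 .
\end{equation}
Write
$$B''=\bigoplus_{i=1}^l\Ol(w_i)\oplus\bigoplus_j\Ol(-b_j),\qquad
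C=\bigoplus_{j=1}^e\Ol(d_j),\qquad w_i>0,\ b_j\geq0 .$$
The total space of $B''$ has homogeneous coordinates $x_0,\dots,x_m$ of degree
$1$, $y_i$ of degree $w_i$ and $s_j$ of degree $-b_j$. On its completion along
the zero section, the sections of $\Ol(t)$ are the series in $k[x][[y,s]]$ which
are homogeneous of degree $t$.

Let $g=(g_1,\dots,g_e)$ be such series, of degrees $d_j$, vanishing on $P$ and
with linear part $B''\to C$. They define a smooth formal scheme $\mathcal Y$, in
which $P$ has normal bundle $N$. The Koszul complex with terms
$\wedge^jC^*\otimes S^{i-j}B''^*$ resolves $S^iN^*$ and has length at most $e$.
Since $m\geq e+3$, it stays exact on applying $H^0_*$, and
\begin{equation}\label{van}
H^1_*(S^iN^*)=H^2_*(S^iN^*)=0 .
\end{equation}
By successive approximation it follows that
\begin{equation}\label{sec}
H^0(\mathcal Y,\Ol(t))=\{\hbox{homogeneous series of degree }t\}/(g).
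\end{equation}
These facts hold for any smooth formal complete intersection of codimension $e$ in
a split bundle over a projective space of dimension at least $e+3$.

\begin{proposition}
One can choose $g$ so that $f$ extends to a morphism $\varphi:\mathcal Y\to X$
whose differential along $P$ is the map in (\ref{tang}).
\end{proposition}

\pf The sequence (\ref{tang}) defines $\varphi$ to first order. Suppose that
$\varphi$ is defined on the $i$-th neighborhood $\mathcal Y_i$ of $P$, and put
$\mathcal S=S^{i+1}N^*$. The obstruction to extending it lies in
$H^1(f^*TX\otimes\mathcal S)$.

Add to $g$ a term $\gamma\in H^0(C\otimes S^{i+1}B''^*)$; this does not change
$\mathcal Y_i$. Locally on $P$, lift $\gamma$ to sections $v_\alpha$ of
$B''\otimes S^{i+1}B''^*$. The substitutions ${\rm id}+v_\alpha$ identify the new
$\mathcal Y_{i+1}$ with the old one, and are the identity on $\mathcal Y_i$. So
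the obstruction changes, up to sign, by the image of the cocycle
$v_\alpha-v_\beta$. This is the image of $\gamma$ under
$$H^0(C\otimes S^{i+1}B''^*)\to H^0(C\otimes\mathcal S)\to
H^1(N\otimes\mathcal S)\to H^1(f^*TX\otimes\mathcal S).$$
The first map is onto by the Koszul complex, and the second by (\ref{van}). The
third is onto because (\ref{van}) gives
$H^1(TP\otimes\mathcal S)=H^2(A_0\otimes\mathcal S)=0$. So a suitable $\gamma$
removes the obstruction. \eop

By (\ref{van}), $\varphi^*H=\Ol(\nu)$. By (\ref{sec}), $\varphi$ is given by a
system $F$ of homogeneous series of degree $\nu$, which satisfy the equations of
$X$ modulo $(g)$. In a homogeneous series, the coefficient of each monomial in
$s$ is a {\it polynomial} in $x,y$. We can therefore define
$$S=k[x,y]/(g(x,y,0)),\qquad Y={\rm Proj}\,S .$$

By 2), $Y$ is smooth of dimension $m+l-e$ along $P=\{y=0\}$. Every closed subset
of dimension at least $l$ of the ambient weighted projective space meets $P$. So
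$Y$ is an irreducible complete intersection, and
\begin{equation}\label{codim}
\hbox{a closed subset of $Y$ missing $P$ has codimension at least }m+1-e .
\end{equation}
In particular $S$ is normal, and it is factorial by \cite{SGA}, XI.3.14. The sums
$\sum d_j$ and $\sum(w_i-1)$ are bounded by 1).

\begin{proposition}
The forms $F(x,y,0)$ have no common zero on $Y$, and $\Ol_Y(1)$ is invertible.
Thus they define a finite morphism $\pi:Y\to X$ with $\pi^*H=\Ol(\nu)$.
\end{proposition}

\pf Both assertions are clear along $P$. Let $(\bar x,\bar y)$ be a point of
${\rm Spec}\,S$ with $\bar y\neq0$. Apply Lemma \ref{tsen} to the coefficients of
the powers of $t$ in $g(x+t\bar x,t^{w_i}\bar y_i,0)$. We find a plane
$\Pi\subset P$ such that
$$\iota(x:t)=(x+t\bar x,\ t^{w_i}\bar y_i),\qquad x\in\Pi,$$
is a rational map $\p^3\dashrightarrow Y$, equal to the identity on $\Pi=\{t=0\}$.

Suppose that $F(\bar x,\bar y,0)=0$. By Lemma \ref{base}, $\iota$ and the
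projection $(x:t)\mapsto x$ induce the same map to $X$. So they are two lifts to
$\mathcal Y$ of one map from the completion of $\p^3$ along $\Pi$. By
(\ref{tang}), two lifts which agree to order $i-1$ differ to order $i$ by an
element of $H^0(\Pi,A_0(-i))=0$. Hence they coincide, contrary to $\bar y\neq0$.

Suppose that some $d>1$ divides the weights of all nonzero coordinates of
$(\bar x,\bar y)$. Then $\bar x=0$, and for fixed $x$ the line
$t\mapsto F(\iota(x:t))$ factors through $t\mapsto t^d$. This is impossible, so
$\Ol_Y(1)$ is invertible. \eop

\step{Step 5. Lifting maps to $Y$.}
Modulo each power of $(s)$, the series $g$ and $F$ are polynomials. They
therefore define a formal thickening $\mathcal W$ of the whole of $Y$ in the
directions $s_j$, together with a morphism $\mathcal W\to X$ extending $\pi$. The
completion of $\mathcal W$ along $P$ is $\mathcal Y$.

Choose an open set $Y^0\supset P$ over which $Y$ is smooth, $\mathcal W$ is
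locally the product of $Y$ with a formal polydisc, and $\mathcal W\to X$ has
surjective differential. There $\mathcal W\to X$ is formally smooth. Let $\A$ be
its relative tangent bundle, restricted to $Y^0$; thus $\A|_P=A_0$.

We may assume that $\A$ is split, with degrees $\leq0$. To see this, apply
(\ref{van}) and (\ref{sec}) to the completion $\hat Y$ of $Y$ along $P$. By the
former, the splitting of $A_0$ extends to $\hat Y$. By the latter,
$H^0(\hat Y,\Ol(t))=S_t=H^0(Y^0,\Ol(t))$. Every vector bundle on $Y^0$ is the
kernel of a map of split bundles, so it too has the same sections on $Y^0$ and on
$\hat Y$. The formal splitting thus comes from a map on $Y^0$ which is an
isomorphism near $P$, and we shrink $Y^0$. By (\ref{codim}), $Y\setminus Y^0$ has
codimension at least $m+1-e$.

\begin{lemma}\label{lift}
Let $T$ be a projective variety with a line bundle $\Ol(1)$, and let
$\psi:T\to X$ be nonconstant, with $\psi^*H=\Ol(\nu)$. Let $T_0\subset T$ be a
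subvariety with ideal $I$, and let $\psi_0:T_0\to Y^0$ lift $\psi|_{T_0}$, with
$\psi_0^*\Ol(1)=\Ol(1)$. Assume that
$$H^1(T_0,I^i/I^{i+1}(-a))=0\quad(i\geq1,\ a\geq0),$$
and that every $\Ol(t)$ has the same sections on $T$ and on its completion
$\hat T$ along $T_0$. Then $\psi_0$ extends to a lift $T\to Y$ of $\psi$.
\end{lemma}

\pf The obstructions to lifting $\psi|_{\hat T}$ to $\mathcal W$ lie in the
groups $H^1(\psi_0^*\A\otimes I^i/I^{i+1})$, which vanish. The lift pulls
$\Ol(1)$ back to $\Ol(1)$, by the hypothesis with $a=0$. So $x,y,s$ pull back to
global sections on $T$. Those coming from $s$ have degree $\leq0$ and vanish on
$T_0$, so they are zero. The others therefore satisfy the equations of $Y$.
Substituted in $F$, they give the coordinates of $\psi$ up to a unit of
$H^0(\hat T,\Ol)=k$. In particular they have no common zero, and they define the
lift. \eop

\begin{proposition}\label{lines}
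The morphism $\pi$ is surjective. If $\eta\in Y^0$, every line $\ell$ with
$\ell(\infty)=\pi(\eta)$ lifts to a map $\p^1\to Y$ taking $\infty$ to $\eta$.
\end{proposition}

\pf Let $\eta$ be any point of $Y$, let $\ell(\infty)=\pi(\eta)$, and let
$z\neq\pi(\eta)$ be any other point on $\ell$. Let $U$ be the universal family
over a component of $M_z$ containing $\ell$; then $\dim U\geq n-\delta$. A
component of $U\times_XY$ through $((\ell,\infty),\eta)$ has dimension at least
$\dim Y-\delta$. It is finite over $Y$ away from $\pi^{-1}(z)$. Cutting it by
general hypersurfaces of $Y$, we obtain a normal projective surface $V$ with a
finite map $\psi_0:V\to Y^0\setminus\pi^{-1}(z)$. If $\eta\in Y^0$, we can make
$V$ pass through $((\ell,\infty),\eta)$.

The family of lines over $V$ is $T=\p(\Ol\oplus\Li)$, and $\psi_0$ lifts its map
to $X$ along $\sigma_\infty$. The bundles $\Li$ and $\psi_0^*\Ol(1)$ have the same
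$\nu$-th power, so after a finite cover of $V$ they are equal. We can also arrange
that $H^1(V,\Li^{-j})=0$ for all $j>0$. For $p=0$ this is Mumford's vanishing
theorem \cite{Mu}. For $p>0$ it holds after pulling back by a high power of
Frobenius, by Serre duality on the normal surface $V$. Finally, the sections of
$\Ol(t)$ on $T$ and on its completion along $\sigma_\infty$ are both
$\bigoplus_{i\geq0}H^0(V,\Li^{t-i})$.

So Lemma \ref{lift} lifts $T$ to $Y$. This proves the second assertion. It also
shows that $z\in\pi(Y)$. Thus $\pi(Y)$ contains every line which meets it. Since
$X$ is chain connected by lines, $\pi(Y)=X$. \eop

It follows that $\dim Y=n$. As $Y$ is Cohen--Macaulay, $\pi$ is flat.

\step{Step 6. The morphism $\pi$ is purely inseparable.}
Factor $\pi$ as $Y\to X_1\to X$, where $X_1$ is normal, the first map is purely
inseparable and the second is separable. Put $\Sigma=\pi(Y\setminus Y^0)$. Let
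$\eta,\eta'\in Y$ lie over the same general point of $X$. We show that some
automorphism of $Y$ over $X$ takes $\eta$ to $\eta'$.

After a homogeneous change of coordinates, the boundedly many coordinates of
weight greater than $1$ vanish at $\eta$. Their zero set is an ordinary projective
space of dimension at least $n-O(1)$. Consider its linear subspaces of dimension
$e+3$ through $\eta$. Those contained in $Y$ form a set of bounded codimension,
which is nonempty by Lemma \ref{tsen}. Those meeting $\pi^{-1}(\Sigma)$ form a set
of codimension at least $m-O(1)$. So there is one, $P'$, contained in
$Y\setminus\pi^{-1}(\Sigma)$.

By Proposition \ref{lines}, the restriction of $\pi$ to each straight line of $P'$
through $\eta$ has a lift to $X_1$ through the image of $\eta'$. This lift is
unique, as $X_1\to X$ is \'etale there. The lifts sweep out a constructible subset
of the unique component of $P'\times_XX_1$ through $(\eta,\eta')$, and this subset
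maps bijectively to $P'$. The component is finite and generically \'etale over
$P'$, so it has degree one. It is thus the graph of a morphism $\theta:P'\to X_1$.

We claim that $\theta$ lifts to $Y$; we may assume $p>0$. For some power $q$ of
$p$, the composite of $\theta$ with the $q$-th power map of $P'$ lifts, and the
lift is given by forms. On a general straight line, $\theta$ itself lifts, by
Proposition \ref{lines} and the uniqueness just used. So these forms restrict to
$q$-th powers on a general straight line. Repeated differentiation and extraction
of $p$-th roots shows that they are $q$-th powers, which proves the claim.

We have obtained $\psi_0:P'\to Y^0$ over $X$, with $\psi_0(\eta)=\eta'$. By
(\ref{van}) and (\ref{sec}) for $P'\subset Y$, Lemma \ref{lift} applies with $T=Y$
and $\psi=\pi$. It extends $\psi_0$ to an endomorphism of $Y$ over $X$. This is
finite of degree one, hence an automorphism.

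Therefore $X_1\to X$ is Galois with group $G={\rm Aut}(Y/X)$. Suppose that
$\gamma\in G$ fixes a prime divisor $D\subset Y$ pointwise. Since $S$ is factorial,
$D$ is an ample Cartier divisor. The set $D\cap Y^0$ is covered by complete curves,
so $H^0(D\cap Y^0,\A(-iD))=0$ for $i\geq1$. Thus $\gamma$ and the identity, which
are two lifts of $\pi$, agree to all orders along $D\cap Y^0$. So $\gamma=1$.

It follows that $X_1\to X$ is \'etale in codimension one, hence \'etale by purity.
So $G$ acts freely on $Y$, and $|G|$ divides $\chi(\Ol_Y)$ (\cite{Fu}, Example
18.3.9). But $\chi(\Ol_Y)=1$, because $\sum d_j$ is less than the sum of the
weights. Hence $G$ is trivial, and part i) is proved. \eop

\noindent
{\bf Proof} (of Theorem \ref{A}, part ii). If $\pi$ has degree one it is an
isomorphism. So we assume that $p>0$ and that $p$ divides $\deg\pi$.

We have $\pi^*h\equiv\Ol(1)$ and $\Ol(1)^n=\prod d_j/\prod w_i$. Since $(-K_X)^n$ is
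an integer, $\deg\pi$ divides $r^n\prod d_j$. This excludes c). In case b) the
index divides $r\leq n+1$, so it equals $r$. Then $h^n$ is an integer and $\deg\pi$
divides $\prod d_j$, which is again impossible.

In case a) there is a very free rational curve missing $\Sigma$ (\cite{Ko},
II.3.7). Let $\Gamma\to Y^0$ be the normalization of its reduced preimage; all
degrees below are taken on $\Gamma$. Let $\mathcal B=\bigoplus\Ol(-b_j)$ be the
normal bundle of $Y^0$ in $\mathcal W$. The tangent bundle of $\mathcal W$ along
$Y^0$ is an extension of $\mathcal B$ by $TY$, and also of $\pi^*TX$ by $\A$. Hence
$\Omega_{Y/X}$ is a quotient of $\A^*$, and
$${\rm coker}(d\pi)={\rm coker}(\A\to\mathcal B),\qquad
\deg\omega_{Y/X}=\deg\mathcal B-\deg\A .$$

The scheme $\Gamma\times_XY$ is finite, flat and Gorenstein over $\Gamma$, and its
tautological section has a nilpotent ideal $I$. By duality,
${\rm Ann}(I)=\omega_{Y/X}^{-1}|_\Gamma$. The last nonzero power of $I$ lies in
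${\rm Ann}(I)$, and it is a quotient of a tensor power of the nef bundle $\A^*$.
Therefore $\deg\mathcal B\leq\deg\A$.

The kernel of $\A\to\mathcal B$ on $\Gamma$ has degree $\leq0$. So the cokernel has
degree at most $\deg\mathcal B-\deg\A\leq0$. It has positive rank, because $\pi$ is
inseparable, and it is a quotient of the ample bundle $\pi^*TX|_\Gamma$. This is a
contradiction. \eop

\noindent
{\bf Proof} (of Theorem \ref{B}). Taking determinants, we see that $X$ is Fano. Let
$f$ be as in $(*_\delta)$, with $f^*TX=\bigoplus\Ol(a_i)$ and
$a_1\leq\dots\leq a_n$. By hypothesis $a_1+\dots+a_{\delta+1}\geq1$, so
$a_{\delta+1}\geq1$. If $a_{\delta+1}\geq2$, the degree would be at least
$1+2(n-\delta-1)>n+1$. Hence $a_{\delta+1}=1$, and
$$h^0(f^*\Omega_X)=\sum_{i\leq\delta+1}(1-a_i)\leq\delta .$$
So Theorem \ref{A} applies. \eop

\section{Comments and remarks}

We first check the converse mentioned in the introduction. Let $X$ be a smooth
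weighted complete intersection with $\Ol(1)$ invertible, of dimension large
compared with $\sum d_j$. Its rational curves of anticanonical degree at most $n+1$
have degree one. The bundle $\Omega_X$ is contained in the cotangent bundle
$\tilde\Omega$ of the cone, which is a quotient of $\bigoplus\Ol(-w_i)$. On such a
curve $h^1(\tilde\Omega)\leq\sum(w_i-1)$ and
$\chi(\tilde\Omega)=\sum(d_j-1)-\sum(w_i-1)$. Hence $(*_\delta)$ holds with
$\delta=\sum(d_j-1)$.

\smallskip
Next we show that the inseparable morphism is needed. The construction, and the
cohomology class in it, are those used by Waldron and Witaszek \cite{WW} for a
fourfold in characteristic two. We carry them out in large dimension in order to
verify the positivity of the tangent bundle.

\begin{proposition}\label{ex}
Let $p>0$ and $n>2p^2$. There are a Fano manifold $X$ of dimension $n$ and an ample
line bundle $L$ such that
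$$-K_X\equiv(n+1-2p^2+p)L,\qquad\wedge^{2p^2+1}TX\hbox{ is ample},\qquad
H^1(X,\Ol_X)\neq0 .$$
In particular $X$ is not a weighted complete intersection.
\end{proposition}

\pf On $k[x_0,\dots,x_n,z]$ consider $\partial=\sum x_i^p\,\partial/\partial x_i$;
it satisfies $\partial^p=0$. Let $R$ be the subring generated by the invariants
$z$, $x_i^p$ and $x_ix_j^p-x_jx_i^p$, and let
$\varphi:\p^{n+1}\to W={\rm Proj}\,R$. After inverting $x_i^p$, the polynomial ring
is free over $R$ with basis $1,x_i,\dots,x_i^{p-1}$, and $R$ is the ring of
invariants.

The map $\partial:\Ol(1-p)\to T\p^{n+1}$ vanishes only where $x=0$, or where $z=0$
and $x\in\p^n(\mathbf F_p)$. Outside this finite set, $\Ol(1)$ has the invariant
local generators $z$ and $(x_ix_j^p-x_jx_i^p)/x_i^p$. There it descends to a line
bundle $L$, the variety $W$ is smooth, and (see \cite{Ek}) we have an exact sequence
$$0\to\Ol(1-p)\to T\p^{n+1}\to\varphi^*TW\to\Ol(p-p^2)\to0 .$$

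Let $d=p(p+1)$. Every monomial of degree divisible by $d$ in variables of weights
$1,p,p+1$ is a product of monomials of degree $d$. So $\Ol_W(d)$ is very ample. A
general member $X$ of this system misses the finite set and is smooth. The formula
for $K_X$ follows by adjunction.

The bundle $\wedge^jTX$ is a quotient of $\wedge^{j+1}TW(-d)|_X$. Put
$G=T\p^{n+1}/\Ol(1-p)$. The pull-back of $\wedge^{j+1}TW(-d)$ is an extension of
$(\wedge^jG)(-2p^2)$ by $(\wedge^{j+1}G)(-d)$. Since $G(-1)$ is spanned, it is
ample on $Y=\varphi^{-1}(X)$ for $j>2p^2$.

Finally, the functions $t_i=(z/x_i)^{p-1}$ satisfy $\partial t_i=z^{p-1}$. So the
differences $t_i-t_j$ form a cocycle of $\Ol_X$. If it were a coboundary, there
would be a regular function $t$ on the hypersurface $Y$ with $\partial t=z^{p-1}$.
But $t$ is constant, and $z^{p-1}\neq0$ on $Y$. \eop

In \cite{An} the following was conjectured for every algebraically closed field.
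Suppose that $X$ is rationally chain connected with respect to an unsplit component
$\mathcal V$ of ${\rm Hom}(\p^1,X)$, and that $f^*E=\Ol(a)^{\oplus s}$ for all
$f\in\mathcal V$. Then $E$ is a sum of copies of one line bundle.

This fails for every $p>0$. For large $n$, the manifold of Proposition \ref{ex}
carries such a family $\mathcal V$, by Step 1. A nonsplit extension $E$ of $\Ol_X$
by $\Ol_X$ is trivial on every rational curve. If $E=M\oplus M$, there would be
nonzero maps $\Ol_X\to M\to\Ol_X$, so $M$ would be trivial; but $h^0(E)=1$. The
failure occurs in the range relevant to adjunction: with $r=n+1-2p^2+p$, the bundle
$L\otimes(E\oplus\Ol^{r-2})$ is ample of rank $r$, and its determinant is
numerically equivalent to $-K_X$.

\smallskip
Two questions remain open. We have not made $n_0(\delta)$ explicit. The Grassmannian
of lines in $\p^{\delta+2}$ satisfies $(*_\delta)$ and shows that
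$n_0(\delta)>2\delta+2$ for $\delta\geq2$; it would be interesting to know whether a
linear bound suffices. We also do not know whether, in positive characteristic,
$(*_\delta)$ can be replaced by its numerical consequence (\ref{low}).

\end{document}
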